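\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\Hc{\mathcal{H}}
\def\V{\mathcal{V}}
\def\Rep{\mathsf{R}}
\def\R{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dom}{dom}
\let\epsilon\varepsilon

\title{Asymptotically one-dimensional diffusions and the classification\\ of homogeneous diffusions on Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a one-parameter family of asymptotically one-dimensional diffusions on the Sierpinski carpet, and on every planar generalized carpet. Their Dirichlet forms are given by an explicit formula. We prove that these processes, their images under a quarter turn and Brownian motion are, up to a constant time change, the only non-degenerate diffusions whose energy is the same in all cells of a given size and is invariant under horizontal and vertical reflection of the cells. We also find the scaling limits of random walks whose anisotropy depends on the level $N$ of the approximating graph. On the standard carpet the limit is Brownian motion, one of the new diffusions, or a diffusion on a shorted carpet, according as the anisotropy is of smaller order than, asymptotically proportional to, or of larger order than $(9/7)^N$. The first and last of these are the large scale and ultraviolet limits of the new diffusions.
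\end{abstract}

\section{Introduction}

Brownian motion on a fractal corresponds to a fixed point of a renormalization map. Hattori, Hattori and Watanabe \cite{HHW} discovered that an infinite backward orbit of the map can define a diffusion as well. Their asymptotically one-dimensional diffusion on the Sierpinski gasket favours one direction more and more strongly at small scales, and yet it approaches Brownian motion at large scales \cite{HK}. Hambly and Yang \cite{HY} found its small scale, or ultraviolet, limit. This lives on a new fractal obtained by shorting the favoured direction. Gu, Lau and Qiu \cite{GLQ} showed that the backward orbits for the gasket give nothing besides these processes and Brownian motion. All of this work uses finite ramification, which makes the renormalization map a rational map in finitely many variables.

On the Sierpinski carpet there is no such reduction. Brownian motion was constructed in \cite{BB89,KZ}, and Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved that it is the only diffusion invariant under all the local symmetries. The study of anisotropic media on the carpet was begun by Barlow, Hattori, Hattori and Watanabe \cite{BHHW95,BHHW}. For a fixed microscopic anisotropy they proved that the ratio of the vertical and horizontal resistances is eventually bounded by an absolute constant. They also singled out anisotropy of order $(9/7)^N$ at level $N$, and predicted that the ratio has a scaling limit in this regime. Recently Cao, Chen and Qiu \cite{CCQ} proved that a fixed anisotropy disappears completely in the limit. Their key result is that, on the standard carpet, the uniqueness theorem survives without the quarter turn symmetry provided that sub-Gaussian heat kernel estimates are assumed.

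This leaves open whether the carpet has an asymptotically one-dimensional diffusion at all, and which other diffusions appear once the quarter turn is given up. We answer both questions for every planar generalized carpet. Here we describe the answer for the standard carpet $K$.

Let $Y^{N,r}$ be the following random walk on the corners of the cells of level $N$. At rate $r$ it picks uniformly a cell containing its position and jumps along a horizontal side of that cell, and at rate $1$ it does the same with a vertical side. Let $K_*$ be the \emph{shorted carpet}, obtained by collapsing each horizontal line segment in $K$ to a point, and let $\pi:K\to K_*$ be the projection. We call a Dirichlet form \emph{homogeneous} if it is non-degenerate and is, for every $n$, a sum of identical copies of one form over the cells of level $n$, this form being invariant under $x\mapsto1-x$ and $y\mapsto1-y$ (Definition~\ref{def:orbit}). Neither scale invariance nor any heat kernel estimate is assumed.

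\begin{thm}\label{thm:sc}
On the standard carpet there are diffusions $X^s$, $0<s<\infty$, with Dirichlet forms $\E^s=s\Hc+\V$, where $\Hc$ and $\V$ are given explicitly in Definition~\ref{def:HV}. There is also a diffusion $X^\infty$ on $K_*$. They have the following properties.
\begin{enumerate}
\item Every homogeneous form is a constant multiple of the form of Brownian motion, of some $\E^s$, or of the image of some $\E^s$ under a quarter turn. All of these are homogeneous.
\item Let $r_N\ge1$ and $\frac32(\frac79)^Nr_N\to s\in[0,\infty]$. If $0<s<\infty$, then $Y^{N,r_N}_{2(28/3)^Nt}$ converges weakly to $X^s_t$. If $s=\infty$, its projection to $K_*$ converges weakly to $X_t^\infty$. If $s=0$, a linear time change of $Y^{N,r_N}$ converges weakly to Brownian motion on $K$.
\item As $s\to\infty$, $\pi(X^s)$ converges weakly to $X^\infty$. As $s\to0$, a linear time change of $X^s$ converges weakly to Brownian motion.
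\item For every $0<s\le\infty$ the spectral dimension of $X^s$, defined through the eigenvalue counting function, is $2\log8/\log(28/3)$.
\end{enumerate}
\end{thm}

Magnification by a factor of $3$ replaces $s$ by $9s/7$, so (3) gives the ultraviolet and the large scale limits. The general statements are Theorems~\ref{thm:class}, \ref{thm:main} and~\ref{thm:spec}.

We never invert the renormalization map. Instead we follow two numbers along an arbitrary orbit, namely the horizontal and vertical conductances of a cell. Planarity shows that they control the oscillation of every function. If their ratio ever exceeds a certain threshold, then both have exact exponential asymptotics, and the two prefactors determine the whole Dirichlet form. Existence follows from this rigidity and compactness.

Several ingredients come from earlier work. The cutting and shorting bounds are used for anisotropic carpets in \cite{BHHW}. Building test functions from cell potentials goes back to \cite{BB90}, and chaining averages over cells to \cite{KZ}. For orbits of bounded anisotropy we use the subtraction argument of \cite{BBKT}, as do Cao, Chen and Qiu. On the standard carpet that part, Proposition~\ref{prop:bounded}, is essentially their uniqueness theorem.

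In Section~2 we set up orbits and prove the oscillation estimates. Section~3 establishes the threshold. In Section~4 we identify and construct the limiting forms, and in Section~5 we pass to the processes by means of Croydon's theorem \cite{Cr}.

\section{Preliminaries}

Fix $L\ge3$ and a proper subset $I$ of $\{0,\dots,L-1\}^2$, and let $\psi_i(z)=(z+i)/L$ for $i\in I$. We make the usual assumptions \cite{BBKT}. The union of the squares $\psi_i([0,1]^2)$ is invariant under the symmetries of $[0,1]^2$, contains the boundary of $[0,1]^2$ and has connected interior, and no $2\times2$ block meets $I$ in just a diagonal pair. The attractor $K$ of the $\psi_i$ is a \emph{planar generalized Sierpinski carpet}. Let $\mu$ be its uniform self-similar probability measure. Constants $C,C_1,C_2$ depend only on $K$, and $C$ may change from line to line.

For a word $w\in I^n$ write $|w|=n$, $\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_n}$ and $f_w=f\circ\psi_w$. The set $K_w=\psi_w(K)$ is an \emph{$n$-cell}. An \emph{antichain} is a finite set of words none of which is a prefix of another. Put $\sigma_1(x,y)=(1-x,y)$ and $\sigma_2(x,y)=(x,1-y)$.

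The level $n$ graph has as vertex set $K^n$ the corners of the $n$-cells, and as edges their sides. The \emph{weight} of an edge is half the number of $n$-cells of which it is a side. Let
\begin{align*}
h(f)&=\tfrac12\big[(f(1,0)-f(0,0))^2+(f(1,1)-f(0,1))^2\big],\\
v(f)&=\tfrac12\big[(f(0,1)-f(0,0))^2+(f(1,1)-f(1,0))^2\big].
\end{align*}
The level $N$ network with anisotropy $r$ has energy
\[ D^r_N(f)=\sum_{|w|=N}\big(r\,h(f_w)+v(f_w)\big). \]

\subsection{Cutting and shorting}

A row of $I$ is \emph{full} if it has $L$ elements. Let $m\ge2$ be the number of full rows, let $I_0\subset I$ be their union, and put $\xi=L/m$. Let $\nu$ be the law of a number in $[0,1]$ whose base $L$ digits are independent and uniform on the indices of the full rows.

Now contract all horizontal edges of the level $1$ graph. Each $1$-cell becomes a unit resistor. Consider the harmonic potential on this network which is $0$ at the bottom and $1$ at the top. Let $k_i$ and $k_i+\theta_i$ be its values at the bottom and top of $K_i$. Define
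\[ \rho=\Big(\sum_{i\in I}\theta_i^2\Big)^{-1},\qquad \beta=\xi/\rho,\qquad
H_n(f)=\xi^n\sum_{|w|=n}h(f_w),\qquad V_n(f)=\rho^n\sum_{|w|=n}v(f_w). \]
We will also use
\[ p(f)=\int\big(f(1,y)-f(0,y)\big)\nu(dy),\qquad
q(f)=\tfrac12\big[f(0,1)+f(1,1)-f(0,0)-f(1,0)\big]. \]
We write $\osc f=\max f-\min f$, and $e(f)$ for the sum of the oscillations of $f$ on the bottom side and on the top side of the unit square. Set
\[ P_n(f)=\xi^n\sum_{|w|=n}p(f_w)^2,\qquad Q_n(f)=\rho^n\sum_{|w|=n}q(f_w)^2,\qquad O_n(f)=\rho^n\sum_{|w|=n}e(f_w)^2, \]
and
\[ M_n(f)=\sup\Big\{\sum_{w\in\mathcal A}\rho^{|w|}(\osc f_w)^2:\ \mathcal A\text{ an antichain of words of length at least }n\Big\}. \]
Since $p(f)=m^{-1}\sum_{i\in I_0}p(f_i)$, the Cauchy--Schwarz inequality gives $P_n\le P_{n+1}$.

\begin{defn}\label{def:HV}
Let
\[ \Hc(f)=\lim_{n\to\infty}P_n(f),\qquad \V(f)=\lim_{n\to\infty}Q_n(f),\qquad \F=\{f\in C(K):\Hc(f)+M_0(f)<\infty\}. \]
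For $0<s<\infty$ let $\E^s=s\Hc+\V$ on $\F$, and $\E^s=\infty$ on $C(K)\setminus\F$.
\end{defn}

We will prove that the limit $\V(f)$ exists for every $f\in\F$. Whenever the right hand sides are defined,
\begin{equation}\label{eq:ss}
\Hc(f)=\xi\sum_i\Hc(f_i),\qquad \V(f)=\rho\sum_i\V(f_i).
\end{equation}

\begin{lem}\label{lem:short}
\begin{enumerate}
\item $1<\rho<\xi<L$. In particular $\beta>1$.
\item There is a continuous $\kappa:K\to[0,1]$, equal to $0$ on the bottom and $1$ on the top, with $\kappa\circ\sigma_1=\kappa$ and $\kappa\circ\psi_i=k_i+\theta_i\kappa$. It satisfies $H_n(\kappa)=\Hc(\kappa)=0$ and $V_n(\kappa)=M_0(\kappa)=1$.
\item For every function $f$ on $K^1$,
\begin{equation}\label{eq:q}
|q(f)|\le\Big(\rho\sum_iq(f_i)^2\Big)^{1/2}+C\Big(\sum_ie(f_i)^2\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The potential $y$ has energy $|I|/L^2<1$, so $\rho>1$. There are $m$ full columns, and each contributes at least $1/L$ to $\sum\theta_i^2$, so $\rho\le\xi$. Equality would force $\theta_i=1/L$ in the full columns and $\theta_i=0$ in the others. This is impossible because $\theta_i$ is constant along the bottom row.

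(2) Suppose that $f:K\to[0,1]$ is continuous, $\sigma_1$-invariant, and equal to $0$ on the bottom and $1$ on the top. Then the functions $k_i+\theta_if$, placed on the cells $K_i$, fit together to form a function of the same kind. This operation is a uniform contraction because $\theta_i^2\le\rho^{-1}<1$. Let $\kappa$ be its fixed point. The identities follow from $p(\kappa)=h(\kappa)=0$ and $\sum_i\rho\theta_i^2=1$.

(3) By harmonicity, the linear functional $q(f)-\rho\sum_i\theta_iq(f_i)$ vanishes when $f$ is constant along horizontal edges. It is therefore a linear combination of the increments along those edges. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The replication map and its orbits}

\begin{defn}
An \emph{energy} is a map $E:C(K)\to[0,\infty]$, lower semicontinuous under uniform convergence, such that
\begin{enumerate}
\item $\dom E=\{E<\infty\}$ is a linear space, $E$ is a quadratic form on it, and $E(1)=0$;
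\item $E(\varphi\circ f)\le E(f)$ for every $1$-Lipschitz $\varphi:\R\to\R$;
\item $E(f\circ\sigma_1)=E(f\circ\sigma_2)=E(f)$.
\end{enumerate}
Its \emph{horizontal conductance} $a(E)$ is the infimum of $E(f)$ over all $f$ equal to $0$ on the left side of the square and $1$ on the right side. Its \emph{vertical conductance} $b(E)$ is defined in the same way using the bottom and top. We call $E$ \emph{non-degenerate} if both lie in $(0,\infty)$. The \emph{replication} of $E$ is the energy $\Rep E(f)=\sum_{i\in I}E(f_i)$.
\end{defn}

\begin{defn}\label{def:orbit}
An \emph{infinite orbit} is a sequence $(E_n)_{n\ge0}$ of energies such that $E_0$ is non-degenerate and $E_n=\Rep E_{n+1}$ on $C(K)$ for every $n$. We then say that $E_0$ is \emph{homogeneous}. An \emph{orbit of length $N<\infty$} is a sequence $E_n=\Rep^{N-n}(ah+bv)$, $0\le n\le N$, where $a,b>0$.
\end{defn}

The word `orbit' covers both cases, with $N=\infty$ in the first. We write
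\[ a_n=a(E_n),\qquad b_n=b(E_n),\qquad r_n=a_n/b_n. \]
In a finite orbit we regard the argument of $E_n$ as a function on $K^{N-n}$, and sides and oscillations then refer to vertices only. Deleting the first few terms of an orbit gives an orbit. So does exchanging $x$ and $y$, which we call \emph{transposition}. A regular Dirichlet form on $L^2(K,\mu)$ is determined by its restriction to $C(K)$, and we call it homogeneous if this restriction is.

\begin{exmp}
Let $\B$ be the Dirichlet form of Brownian motion on $K$. In the plane it is a resistance form whose domain is a dense subspace of $C(K)$ \cite{BB99}. It is invariant under the symmetries of the square, and $\B=\rho_B\Rep\B$ on $C(K)$ for some $\rho_B>0$; see \cite[Theorems 1.2 and 4.32]{BBKT}, \cite[Proposition 5.1]{Hi} and the summary in \cite[Section 2]{Ka}. Thus $(\rho_B^n\B)_n$ is an infinite orbit with $r_n=1$. We normalize by $b(\B)=1$.
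\end{exmp}

Every energy satisfies $E(f^2)\le4\|f\|_\infty^2E(f)$. Polarization gives the usual inequality
\begin{equation}\label{eq:leib}
E(fg)^{1/2}\le2\|f\|_\infty E(g)^{1/2}+2\|g\|_\infty E(f)^{1/2}.
\end{equation}
By truncation and averaging, the infimum defining $a(E)$ can be restricted to functions $u$ with $0\le u\le1$, $u\circ\sigma_1=1-u$ and $u\circ\sigma_2=u$. We call these \emph{horizontal potentials}, and their transposes \emph{vertical potentials}.

\begin{lem}\label{lem:basic}
Let $E$ be an energy.
\begin{enumerate}
\item $\rho\,a(\Rep E)\le a(E)\le\xi\,a(\Rep E)$, and the same holds for $b$.
\item If $E$ is non-degenerate, there are probability measures $\lambda,\hat\lambda$ on $[0,1]$ such that, for all $f$,
\[ a(E)\Big(\int(f(1,y)-f(0,y))\lambda(dy)\Big)^2+b(E)\Big(\int(f(x,1)-f(x,0))\hat\lambda(dx)\Big)^2\le E(f). \]
\end{enumerate}
\end{lem}

\begin{proof}
The odd and even parts of $f$ under $\sigma_1$ are $E$-orthogonal. Truncating the odd part shows that
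\begin{equation}\label{eq:odd}
E(f)\ge a(E)\delta^2\quad\text{if }f(1,y)-f(0,y)\ge\delta>0\text{ for all }y.
\end{equation}

(1) Let $f$ be $0$ on the left and $1$ on the right. The sum of the $f_i$ over a full row satisfies \eqref{eq:odd} with $\delta=1$. Hence each full row contributes at least $a(E)/L$ to $\Rep E(f)$, and $a(E)\le\xi\,a(\Rep E)$. If $\hat u$ is a vertical potential, the functions $k_i+\theta_i\hat u$ fit together, and so $b(\Rep E)\le\rho^{-1}E(\hat u)$. The two remaining inequalities follow by transposition.

(2) By \eqref{eq:odd}, the convex set $\{f(1,\cdot)-f(0,\cdot):E(f)\le a(E)\}$ misses the open convex set of continuous functions which exceed $1$ everywhere. A separating functional must be a positive measure, and we normalize it to a probability measure $\lambda$. Its integral is at most $1$ on the first set, and this remains true after averaging $\lambda$ with its reflection. By scaling, the first term in (2) is at most $E(f)$. Choose a symmetric $\hat\lambda$ in the same way. The first term depends only on the odd part of $f$ and the second only on the even part, so the two estimates add.
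\end{proof}

Thus all members of an orbit are non-degenerate, and
\begin{equation}\label{eq:crude}
\rho\le\frac{a_{n+1}}{a_n}\le\xi,\qquad \rho\le\frac{b_{n+1}}{b_n}\le\xi,\qquad \beta^{-1}\le\frac{r_{n+1}}{r_n}\le\beta.
\end{equation}
For each $E_n$ fix measures as in (2). In a finite orbit they are carried by vertices. We call the resulting averages of $f$ over the four sides its \emph{side means at level $n$}. Let $p_n(f)$ be the right mean minus the left mean, and $q_n(f)$ the top mean minus the bottom mean. Then
\begin{equation}\label{eq:flux}
a_np_n(f)^2+b_nq_n(f)^2\le E_n(f),\qquad |q(f)-q_n(f)|\le e(f).
\end{equation}
We also fix horizontal and vertical potentials $u_n,\hat u_n$ with
\[ E_n(u_n)\le(1+2^{-n})a_n,\qquad E_n(\hat u_n)\le(1+2^{-n})b_n. \]
By symmetry they are $E_n$-orthogonal.

\begin{lem}\label{lem:interp}
Let $n+k\le N$. Every $g:K^k\to\R$ has an extension $f$ with
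\[ E_n(f)\le C\sum_{|w|=k}\big(a_{n+k}h(g_w)+b_{n+k}v(g_w)\big). \]
On each $k$-cell, and on each of its sides, $f$ lies between the extreme values of $g$ at the corresponding corners.
\end{lem}

\begin{proof}
Write $u=u_{n+k}$, $\hat u=\hat u_{n+k}$ and $g_{ij}=g_w(i,j)$. Put
\[ f_w=g_{00}+(g_{10}-g_{00})u+(g_{01}-g_{00})\hat u+d\,u\hat u,\qquad d=g_{11}-g_{10}-g_{01}+g_{00}. \]
These functions agree where cells meet, because $u(x,0)=u(x,1)$ and $\hat u(0,y)=\hat u(1,y)$. The estimate follows from \eqref{eq:leib} and $d^2\le4\min(h(g_w),v(g_w))$.
\end{proof}

\subsection{Oscillation estimates}

Decomposing into small cells shows that every member $E$ of an infinite orbit is local:
\begin{equation}\label{eq:local}
E(f+g)=E(f)+E(g)\quad\text{if $f,g\in C(K)$ have disjoint supports.}
\end{equation}
The next lemma rests on the fact that horizontal and vertical crossings of a square must meet.

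\begin{lem}\label{lem:turn}
Let $E$ be a member of an orbit. Let $\alpha,\alpha',\hat\alpha,\hat\alpha'$ be probability measures on the left, right, bottom and top sides respectively. Suppose that $|\alpha f-\alpha'f|\le AE(f)^{1/2}$ and $|\hat\alpha f-\hat\alpha'f|\le\hat AE(f)^{1/2}$ for all $f$. Then each of $\alpha f,\alpha'f$ is within $(A+\hat A)E(f)^{1/2}$ of each of $\hat\alpha f,\hat\alpha'f$.
\end{lem}

\begin{proof}
All cases are alike, so we bound $\alpha f-\hat\alpha f$ from above. If the bound fails, choose $t',t$ with
\[ \hat\alpha f+\hat AE(f)^{1/2}<t'<t<\alpha f-AE(f)^{1/2}. \]
We claim that a connected component of $\{f\ge t\}$ meets both vertical sides. If not, this compact set splits into disjoint compact sets $Z,Z'$, where $Z$ misses the right side and $Z'$ misses the left side. The function $g=(f-t)^+1_Z$ is continuous, and $E(g)\le E((f-t)^+)\le E(f)$ by \eqref{eq:local}. Hence
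\[ \alpha f-t\le\alpha g-\alpha'g\le AE(f)^{1/2}, \]
contrary to the choice of $t$. In a finite orbit we use components in the graph, and let $Z$ be the union of those which meet the left side. Then $E(g)\le E(f)$ holds edge by edge, and the conclusion is the same.

Similarly, a component of $\{f\le t'\}$ meets both horizontal sides. The two components must intersect, which is impossible.
\end{proof}

\begin{prop}\label{prop:osc}
Let $\gamma=\log\rho/(4\log L)$. In every orbit,
\begin{align}
\osc f&\le C\big(E_n(f)/(a_n\wedge b_n)\big)^{1/2},\label{eq:osc}\\
e(f)&\le Cr_n^{-\gamma}\big(E_n(f)/b_n\big)^{1/2}\qquad\text{if }r_n\ge1.\label{eq:edge}
\end{align}
\end{prop}

\begin{proof}
Put $\epsilon_n(f)=(E_n(f)/(a_n\wedge b_n))^{1/2}$. By \eqref{eq:crude}, $\epsilon_{n+1}(f_i)\le\rho^{-1/2}\epsilon_n(f)$. By \eqref{eq:flux} and Lemma~\ref{lem:turn}, the four side means of $f$ at level $n$ differ by at most $2\epsilon_n(f)$. Two $1$-cells with a common side have the same mean on it, and any two $1$-cells are joined by a chain of such pairs. So all the side means at level $n+1$ of all the $f_i$ are within $C\epsilon_n(f)$ of each other.

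To compare the two levels, let $\alpha f$ be the left mean of $f_{(0,0)}$ and $\alpha'f$ the right mean of $f_{(L-1,0)}$, both at level $n+1$. Summing along the bottom row gives $|\alpha f-\alpha'f|\le L\epsilon_n(f)$ for all $f$. Apply Lemma~\ref{lem:turn} to this pair and to the bottom and top means at level $n$. It follows that the bottom mean of $f$ at level $n$ is within $C\epsilon_n(f)$ of the bottom mean of each $f_i$ at level $n+1$.

Now iterate along a nested sequence of cells containing a point $z$. The errors form a geometric series, and the means converge to $f(z)$. This proves \eqref{eq:osc}. In a finite orbit we stop at level $N$, where \eqref{eq:osc} is clear.

For \eqref{eq:edge}, choose $k$ with $L^k\le r_n^{1/2}<L^{k+1}$, and suppose first that $n+k\le N$. Consider the $L^k$ cells of level $k$ along the bottom side. By \eqref{eq:flux}, the means at level $n+k$ on their vertical sides differ by at most
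\[ (L^kE_n(f)/a_{n+k})^{1/2}\le r_n^{-1/4}(E_n(f)/b_n)^{1/2}. \]
By \eqref{eq:osc} and \eqref{eq:crude}, the oscillation of $f$ on each of these cells is at most $C\rho^{-k/2}(E_n(f)/b_n)^{1/2}$. Since $\gamma<1/4$, this gives the bound on the bottom side. If $n+k>N$, we sum the increments along the bottom edges directly and obtain the bound $(2L^kE_n(f)/a_n)^{1/2}$. The top side is treated in the same way.
\end{proof}

Two points at distance less than $L^{-n}$ lie in intersecting $n$-cells. Hence \eqref{eq:osc} and \eqref{eq:crude} give
\begin{equation}\label{eq:holder}
|f(z)-f(z')|^2\le C|z-z'|^{4\gamma}E_0(f)/(a_0\wedge b_0).
\end{equation}
For an energy $E$ let $R_E(z,z')=\sup\{|f(z)-f(z')|^2:E(f)\le1\}$.

\begin{cor}\label{cor:res}
A homogeneous energy $E$ is a resistance form, and $R_E$ induces the Euclidean topology. It is a strongly local regular irreducible Dirichlet form on $L^2(K,\mu)$, and it defines a diffusion from every starting point.
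\end{cor}

\begin{proof}
By \eqref{eq:holder}, only constants have zero energy and $R_E$ is finite and continuous. The same estimate and lower semicontinuity show that $\dom E$ is complete modulo constants. By Lemma~\ref{lem:interp} the domain is dense in $C(K)$. So $E$ is a regular resistance form, and the two topologies agree by compactness. The rest follows from \eqref{eq:local} and \cite[Theorems 9.4 and 9.9]{Ki}.
\end{proof}

\section{Non-fixed-point orbits}

We will show that a strongly anisotropic orbit attains the extreme rates in \eqref{eq:crude}, with $a_n$ growing like $\xi^n$ and $b_n$ like $\rho^n$. This needs a function which crosses the carpet horizontally and has both $H_k$ and $V_k$ bounded. The function $x$ will not do, as $H_k(x)=(|I|/mL)^k\to\infty$. We therefore flatten it in the rows which are not full, leaving thin boundary layers.

Let $c_k$ be the minimum of $H_k(f)$ over functions on $K^k$ equal to $0$ on the left and $1$ on the right. For $1\le j\le L-1$ let $\omega_j$ be the harmonic mean of the weights of the $L$ edges of level $1$ at height $j/L$, with $\omega_j=0$ if one of these edges is absent. Put
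\[ c_K=\frac1{m-1}\sum_{j=1}^{L-1}\omega_j. \]
This is positive because the bottom row is full.

\begin{lem}\label{lem:test}
We have $c_k\to c_K$. For each $\epsilon>0$ there is $C_\epsilon<\infty$ with the following property. For every $k$ some $\phi:K^k\to\R$, equal to $0$ on the left and $1$ on the right, satisfies
\[ H_k(\phi)\le c_k+\epsilon,\qquad V_k(\phi)\le C_\epsilon. \]
\end{lem}

\begin{proof}
Call a height \emph{marked, of generation $g\ge1$,} if its base $L$ expansion is $0.y_1\dots y_g$, where $y_1,\dots,y_{g-1}$ index full rows and $y_g\ne0$. The heights $0$ and $1$ are marked of generation $0$. There are at most $Cm^k$ marked heights of generation at most $k$.

The minimization defining $c_k$ separates over the heights. At an unmarked height the line of horizontal edges is broken, and the minimum is $0$. At a marked height of generation $g\ge1$ the weights have period $L^{1-g}$, and the minimum is $m^{-k}\omega_{y_g}$. The heights $0$ and $1$ contribute $m^{-k}/2$ each. Hence
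\[ c_k=m^{-k}\Big(1+\sum_{g=1}^km^{g-1}\sum_j\omega_j\Big)\to c_K. \]

\emph{Boundary layers.} Let $\epsilon\le1$. We construct inductively $\phi_k:K^k\to[0,1]$, equal to $x$ at the marked heights and on the vertical sides, such that the unmarked heights contribute at most $\epsilon$ to $H_k(\phi_k)$ and $V_k(\phi_k)\le\Lambda$. Here $\Lambda$ will depend on $\epsilon$ but not on $k$. A marked height contributes at most $m^{-k}$, so these properties imply $H_k(\phi_k)\le C$. Take $\phi_0=x$.

A \emph{gap cell} of generation $g$ is a cell $K_w$ with $w\in I_0^{g-1}\times(I\setminus I_0)$. There are at most $C(mL)^g$ of them. They form maximal horizontal \emph{runs} of fewer than $L$ cells each. The top and bottom of a run are at marked heights, and different runs meet only at marked heights. A $k$-cell which lies in no gap cell has all its corners at marked heights, and so contributes nothing to $V_k(\phi_k)$. It remains to define $\phi_k$ on each run of generation $g\le k$.

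Let $x_0$ be the abscissa of one end of the run. If the run touches a vertical side of the square, we choose that end. Fix $\delta>0$ with $(\rho L)^\delta<\beta$, and put $j=j_g=j_0+\lfloor\delta g\rfloor$, where $j_0\ge1$ is chosen below.

Suppose that $g+j\le k$. On a $(g+j)$-cell $K_w$ along the top of the run, with left side at abscissa $x_w$, set
\[ (\phi_k)_w=x_0+\big(x_w-x_0+L^{-g-j}\phi_{k-g-j}\big)\kappa. \]
Along the bottom use $1-\kappa$ in place of $\kappa$. In the rest of the run set $\phi_k=x_0$. The pieces match, and they give $x$ on the top and bottom of the run and $x_0$ on the chosen end.

At most $C(mL)^gL^j$ cells $K_w$ are used in generation $g$. The bracket has modulus at most $L^{1-g}$, and $\kappa$ is constant along horizontal edges and has $V_n(\kappa)=1$. Therefore the runs of generation $g$ contribute to $H_k(\phi_k)$ at most
\[ C(mL)^gL^j\xi^{g+j}L^{-2g-2j}=Cm^{-j}, \]
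and to $V_k(\phi_k)$ at most
\[ C(mL)^gL^j\rho^{g+j}\big(L^{-2g-2j}\Lambda+L^{-2g}\big)=C\beta^{-g}\big((\rho/L)^j\Lambda+(\rho L)^j\big). \]

If $g+j>k$, set $\phi_k=x$ on the top and bottom of the run and $\phi_k=x_0$ at its other vertices. There is then no horizontal contribution at unmarked heights. The vertical contribution of generation $g$ is at most $C(mL)^gL^{k-g}\rho^kL^{-2g}\le C\beta^{-g}(\rho L)^j$.

The induction therefore closes if
\[ C\sum_{g\ge1}m^{-j_g}\le\epsilon,\qquad C\sum_{g\ge1}\beta^{-g}\big((\rho/L)^{j_g}\Lambda+(\rho L)^{j_g}\big)\le\Lambda. \]
All the series converge. Choose $j_0$ so that the first inequality holds and the coefficient of $\Lambda$ on the left of the second is at most $1/2$. Then take $\Lambda$ large.

\emph{Correction.} Fix $j_1$ so large that, for every $k$, the marked heights of generations $1,\dots,k-j_1$ contribute at most $\epsilon$ to $H_k(\phi_k)$. At each marked height of generation $g>(k-j_1)^+$, replace $x$ by a minimizer for that height. If the line is unbroken, the minimizer agrees with $x$ at the multiples of $L^{1-g}$. If it is broken, use on each component the abscissa of an endpoint, choosing $0$ or $1$ where possible. This changes at most $C(mL)^k$ values, each by at most $L^{j_1-k}$. So the change has $V_k$ at most $CL^{2j_1}\beta^{-k}$. The resulting function has $H_k\le c_k+2\epsilon$, and its $V_k$ is bounded independently of $k$.
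\end{proof}

\begin{lem}\label{lem:b}
In every orbit, if $n<N$ and $r_n\ge\beta$, then $b_{n+1}\le\rho(1+C_1r_n^{-\gamma})b_n$.
\end{lem}

\begin{proof}
Let $f$ be $0$ on the bottom and $1$ on the top, so that $q(f)=1$. We have $r_{n+1}\ge r_n/\beta\ge1$. Inserting \eqref{eq:flux} and \eqref{eq:edge} for the functions $f_i$ into \eqref{eq:q} gives
\[ 1\le(1+Cr_n^{-\gamma})\big(\rho E_n(f)/b_{n+1}\big)^{1/2}. \]
Now take the infimum over $f$.
\end{proof}

\begin{prop}\label{prop:escape}
There is $r_*>1$, depending only on $K$, such that in every orbit with $r_n\ge r_*$ we have, for all $k\ge0$ with $n+k\le N$,
\[ b_{n+k}\le2\rho^kb_n,\qquad a_{n+k}\ge C^{-1}\xi^ka_n,\qquad r_{n+k}\ge\beta^{k+1}. \]
\end{prop}

\begin{proof}
Lemmas~\ref{lem:interp} and~\ref{lem:test} give
\[ a_n\le C_2\big(\xi^{-k}a_{n+k}+\rho^{-k}b_{n+k}\big). \]
Take $r_*\ge4C_2\beta$. If the first assertion holds for some $k$, then the second term on the right is at most $2C_2b_n\le a_n/2$. Hence
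\[ a_{n+k}\ge\frac{\xi^ka_n}{2C_2},\qquad r_{n+k}\ge\frac{\beta^kr_*}{4C_2}\ge\beta^{k+1}. \]
The first assertion holds for $k=0$. If it holds for $0,\dots,k$, then Lemma~\ref{lem:b} gives
\[ b_{n+k+1}\le\rho^{k+1}b_n\prod_{j\ge0}\Big(1+C_1\Big(\frac{4C_2}{\beta^jr_*}\Big)^\gamma\Big). \]
For $r_*$ large the product is at most $2$, which completes the induction.
\end{proof}

It follows that an infinite orbit is of exactly one of three types. It is \emph{horizontal} if $r_n\ge r_*$ for some $n$, \emph{vertical} if its transpose is horizontal, and \emph{balanced} if $r_*^{-1}<r_n<r_*$ for all $n$. In particular, an orbit in which $r_n$ is bounded above and away from zero is balanced. For a horizontal orbit, \eqref{eq:crude} and Proposition~\ref{prop:escape} give
\begin{equation}\label{eq:AB}
\xi^{-n}a_n\downarrow A,\qquad \rho^{-n}b_n\uparrow B,\qquad\text{with }A,B\in(0,\infty).
\end{equation}

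\section{Construction and classification of the limiting forms}

\subsection{Horizontal orbits}

\begin{prop}\label{prop:rigid}
Let $(E_n)$ be a horizontal orbit, with $A,B$ as in \eqref{eq:AB}. Then $\dom E_0=\F$, the limit $\V$ exists on $\F$, and $E_0=A\Hc+B\V$ on $\F$.
\end{prop}

\begin{proof}
We first show that the two forms are comparable, and then remove the constant. Each step applies also to the shifted orbit $(E_{n+k})_{k\ge0}$, whose constants are $A\xi^n$ and $B\rho^n$. Put $\delta_n=\sum_{k\ge n}r_k^{-\gamma}$, which decreases to $0$.

\emph{Step 1: the lower bound.} Let $f\in\dom E_0$. By \eqref{eq:osc} and \eqref{eq:crude}, $M_0(f)\le CE_0(f)/(a_0\wedge b_0)$. By \eqref{eq:edge}, $O_k(f)\le Cr_k^{-2\gamma}E_0(f)/b_0$ when $r_k\ge1$. By \eqref{eq:q} and Minkowski's inequality,
\[ Q_k(f)^{1/2}\le Q_{k+1}(f)^{1/2}+CO_{k+1}(f)^{1/2}. \]
The errors are summable and $Q_k\le M_0$, so $Q_k(f)$ converges. For the shifted orbits the same estimates give, for large $n$, all $g\in\dom E_n$ and all $k\ge0$,
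\begin{equation}\label{eq:Qk}
Q_k(g)^{1/2}+O_k(g)^{1/2}\le\V(g)^{1/2}+C\delta_n\big(E_n(g)/b_n\big)^{1/2}.
\end{equation}

Since $O_n(f)\to0$, \eqref{eq:flux} shows that $\rho^n\sum_{|w|=n}q_n(f_w)^2\to\V(f)$. Next fix a word $w$ of length $l$. The sum $m^{-k}\sum_{w'\in I_0^k}p_{l+k}(f_{ww'})$ telescopes along each row. It equals the integral of $f_w(1,y)-f_w(0,y)$ against a measure which places mass $m^{-k}$ in each full row of level $k$. Hence it tends to $p(f_w)$ as $k\to\infty$. By the Cauchy--Schwarz inequality,
\[ P_l(f)\le\liminf_n\ \xi^n\sum_{|w|=n}p_n(f_w)^2. \]
Summing \eqref{eq:flux} over the $n$-cells, and letting $n\to\infty$ and then $l\to\infty$, we obtain
\[ A\Hc(f)+B\V(f)\le E_0(f). \]
In particular $\dom E_0\subset\F$.

\emph{Step 2: an upper bound.} We claim that for $f\in\F$,
\begin{equation}\label{eq:upper}
E_0(f)\le C\big(A\Hc(f)+B\lim_nM_n(f)\big).
\end{equation}
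Fix $n$ and $g\in\F$. We build a Whitney type replacement $\tilde g$ for $g$ which keeps its values on the horizontal sides.

Let $S_k$ be the union of the $k$-cells along the bottom side, so that $S_0=K$. Let $S_k'$ be the union of the $(k+1)$-cells in $S_k$ along its top. Define $G_k$ on each $k$-cell $K_w\subset S_k$ by
\[ (G_k)_w=c+(c'-c)u_{n+k}. \]
Here $c$ and $c'$ are the means of $g_w(0,\cdot)$ and $g_w(1,\cdot)$ with respect to $\nu$ if $k=0$, and with respect to $\nu$ conditioned on $[1-1/L,1]$ if $k\ge1$. Each $G_k$ is continuous on $S_k$.

For $k\ge1$, on each $(k+1)$-cell of $S_k'$ put
\[ \tilde g=G_k+\hat u\,(G_{k-1}-G_k), \]
where $\hat u$ is the copy of $\hat u_{n+k+1}$ on that cell. On the rest of $S_k\setminus S_{k+1}$ put $\tilde g=G_k$, and on the bottom side put $\tilde g=g$. Use the mirror image of this construction in the top row of $1$-cells, and put $\tilde g=G_0$ between the top and bottom rows. Then $\tilde g$ is continuous and lies between $\min g$ and $\max g$. Its restriction to a vertical side is determined by the restriction of $g$ to that side, by the same rule for both sides.

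We estimate its energy. The function $G_0$ has energy at most $2a_n\Hc(g)$. For $k\ge1$, the difference $c'-c$ is the sum of $p(g_{wi})$ over $i$ in the top row. So the energy of $G_k$, summed over the cells of $S_k$, is at most
\[ Ca_n\sum_{|w|=k+1,\ K_w\subset S_k'}\xi^{|w|}\Hc(g_w). \]
The cells occurring for different $k\ge1$ do not overlap. By \eqref{eq:ss}, the sum over $k$ is at most $Ca_n\Hc(g)$.

By \eqref{eq:leib}, the only further cost is $Cb_{n+k+1}\sup|G_k-G_{k-1}|^2$ for each cell of $S_k'$, and $b_{n+k+1}\le B\rho^{n+k+1}$. For $k=1$ we have $|G_1-G_0|\le\osc g$. For $k\ge2$, consider a $(k-1)$-cell in $S_{k-1}$. On it, $G_{k-1}$ and $G_k$ lie between the extreme values of $g$ on its parts in $S_{k-1}'$ and $S_k'$. These two rows are joined by the $(k+1)$-cells along its left side above $S_{k+1}$. Hence on this cell $|G_k-G_{k-1}|^2\le C\sum(\osc g_w)^2$, where the sum is over its $(k+1)$-cells not contained in $S_{k+1}$. As $k$ ranges over the integers of one parity, these cells do not overlap. The total further cost is thus at most $CB\rho^nM_0(g)$.

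To justify the infinite sum, apply the estimates to the function obtained by replacing $\tilde g$ by $G_j$ on $S_{j+1}$, and likewise at the top. These functions converge uniformly to $\tilde g$ as $j\to\infty$. By lower semicontinuity,
\[ E_n(\tilde g)\le C\big(a_n\Hc(g)+B\rho^nM_0(g)\big). \]

Now replace $f_w$ by $\widetilde{f_w}$ in each $n$-cell. The pieces match, so the result $f^{(n)}$ is continuous, and $f^{(n)}\to f$ uniformly. Moreover $E_0(f^{(n)})\le C(\xi^{-n}a_n\Hc(f)+BM_n(f))$. This proves \eqref{eq:upper}, and hence $\dom E_0=\F$.

\emph{Step 3: comparability.} The oscillation of $g$ over the four corners is at most $|q(g)|+e(g)$. Following a nested sequence of cells down to a point, we get
\[ \osc g\le C\sum_{k\ge1}\max_{|w|=k}\big(|q(g_w)|+e(g_w)\big)\le C\sum_{k\ge1}\rho^{-k/2}\big(Q_k(g)^{1/2}+O_k(g)^{1/2}\big). \]
By \eqref{eq:Qk}, $(\osc g)^2\le C\V(g)+C\delta_n^2E_n(g)/b_n$ for large $n$. Apply this at level $|w|$ to each $g=f_w$ in an antichain, and sum. This gives $M_n(f)\le C\V(f)+C\delta_n^2E_0(f)/b_0$. Together with Steps 1 and 2, applied to the shifted orbits, we obtain
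\begin{equation}\label{eq:comp}
\bar E_n\le E_n\le C\bar E_n\quad\text{on }\F,\qquad\text{where }\bar E_n=A\xi^n\Hc+B\rho^n\V.
\end{equation}

\emph{Step 4: equality.} For $g\in\F$ set
\[ J_n(g)=A\xi^np(g)^2+B\rho^nq(g)^2,\qquad \Pi_ng=p(g)u_n+q(g)\hat u_n. \]
The terms $o(1)$ below are uniform in $g$. From $p(g)^2\le\Hc(g)$, \eqref{eq:Qk} with $k=0$, and \eqref{eq:comp},
\[ J_n(g)\le(1+o(1))\bar E_n(g). \]
From \eqref{eq:AB}, \eqref{eq:comp} and the orthogonality of the potentials,
\begin{equation}\label{eq:Pi}
\bar E_n(\Pi_ng)\le E_n(\Pi_ng)\le(1+o(1))J_n(g).
\end{equation}
We have $p(u_n)=q(\hat u_n)=1$ and $q(u_n)=p(\hat u_n)=0$, so $J_n(g+\Pi_ng)=4J_n(g)$. The parallelogram law for $\bar E_n$ now gives
\begin{align*}
\bar E_n(g-\Pi_ng)&=2\bar E_n(g)+2\bar E_n(\Pi_ng)-\bar E_n(g+\Pi_ng)\\
&\le2\bar E_n(g)-(2-o(1))J_n(g).
\end{align*}
Take $g=f_w$ and sum over $|w|=n$. We have $\sum\bar E_n(f_w)=\bar E_0(f)$, while
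\[ \sum_{|w|=n}J_n(f_w)=AP_n(f)+BQ_n(f)\to\bar E_0(f). \]
Thus $\sum\bar E_n(f_w-\Pi_nf_w)\to0$, and by \eqref{eq:comp} the same is true with $E_n$ in place of $\bar E_n$. By the triangle inequality and \eqref{eq:Pi},
\[ E_0(f)=\lim_n\sum_{|w|=n}E_n(\Pi_nf_w)\le\bar E_0(f).\qedhere \]
\end{proof}

\subsection{Balanced orbits}

We use the folding map of \cite{BB99,BBKT},
\[ T(x,y)=\big(\operatorname{dist}(Lx,2\mathbb Z),\operatorname{dist}(Ly,2\mathbb Z)\big). \]
It maps $K$ continuously to itself, and each $T\circ\psi_i$ lies in the group generated by $\sigma_1$ and $\sigma_2$. So in an infinite orbit
\begin{equation}\label{eq:fold}
E_n(g)=|I|^{-n}E_0(g\circ T^n).
\end{equation}
In particular $E_0$ determines the orbit.

\begin{prop}\label{prop:bounded}
If $(E_n)$ is balanced, then $E_0$ is a constant multiple of $\B$.
\end{prop}

\begin{proof}
Let $(E_n')$ be another balanced orbit. Given a non-constant $f\in\dom E_0$, extend $f|_{K^n}$ by Lemma~\ref{lem:interp} for the primed orbit. Lower semicontinuity and \eqref{eq:osc} give
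\[ E_0'(f)\le C\liminf_n\ a_n'\sum_{|w|=n}(\osc f_w)^2\le C\ell E_0(f),\qquad \ell=\liminf_n\frac{a_n'}{a_n}. \]
Similarly $E_0\le C\ell'E_0'$, with $\ell'=\liminf a_n/a_n'$. Non-degeneracy forces $\ell,\ell'>0$. Hence both are finite and $\ell\ell'\le1$.

Taking $E_0'=\B$, we find that $\dom E_0=\dom\B$. Moreover the infimum $t_-$ and the supremum $t_+$ of $E_0/\B$ over non-constant functions satisfy
\begin{equation}\label{eq:hilbert}
0<t_-\le t_+\le Ct_-,
\end{equation}
with the same $C$ for every balanced orbit.

Let $0<t<t_-$. Put $E_n''=E_n-t\rho_B^n\B$ on $\dom\B$, and $E_n''=\infty$ elsewhere. By \eqref{eq:fold},
\begin{equation}\label{eq:diff}
(t_--t)\rho_B^n\B\le E_n''\le(t_+-t)\rho_B^n\B.
\end{equation}
We check that $E_n''$ is an energy. A uniformly convergent sequence on which $E_n''$ is bounded converges weakly in the Hilbert space $\dom\B$. A bounded non-negative quadratic form is weakly lower semicontinuous, so $E_n''$ is lower semicontinuous.

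For the contraction property, let $E$ be any member of an infinite orbit. Let $f,g\in\dom E$ be non-negative with $fg=0$. Then $E(f+g)=E(|f-g|)\le E(f-g)$. Conversely, by \eqref{eq:local},
\[ E(f-g)\le\liminf_{\epsilon\downarrow0}E\big((f-\epsilon)^+-(g-\epsilon)^+\big)=\liminf_{\epsilon\downarrow0}E\big((f+g-\epsilon)^+\big)\le E(f+g). \]
So $f$ and $g$ are orthogonal. Consequently the truncations of one function to non-overlapping intervals are orthogonal for both $E_n$ and $\B$, and hence for $E_n''$. This gives $E_n''(\varphi\circ f)\le E_n''(f)$ for piecewise linear $1$-Lipschitz $\varphi$. The general case follows by lower semicontinuity.

Thus $(E_n'')$ is an infinite orbit. Its anisotropy is bounded above and away from zero by \eqref{eq:diff}, so it is balanced. Applying \eqref{eq:hilbert} to it gives $t_+-t\le C(t_--t)$. Letting $t\uparrow t_-$ shows that $t_+=t_-$.
\end{proof}

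\subsection{The shorted carpet}

Write $z\sim z'$ if $z=z'$ or the segment $[z,z']$ is horizontal and contained in $K$. Let $K_*=K/{\sim}$, with projection $\pi$.

\begin{lem}\label{lem:classes}
\begin{enumerate}
\item A continuous function $f$ has $\Hc(f)=0$ if and only if it is constant on each class.
\item For $z\in K$ and any neighbourhood $U$ of its class, there is $\eta\in\F$, supported in $U$, with $\Hc(\eta)=0$ and $\eta(z)=1$.
\item Some non-zero $\eta\in\F$ with $\Hc(\eta)=0$ vanishes on the boundary of the square.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $[0,1]\times\operatorname{supp}\nu\subset K$, a function which is constant on classes has $p(f_w)=0$ for all $w$. Conversely, suppose that all $p(f_w)$ vanish. Summing along parts of full rows of level $k$, and letting $k\to\infty$, shows that each $f_w$ is constant on $[0,1]\times\{y\}$ for every $y\in\operatorname{supp}\nu$.

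A horizontal segment in $K$ of positive length is covered, for large $n$, by finitely many images of such lines under maps $\psi_w$ with $|w|=n$. If its height is a multiple of $L^{-n}$, we use $y=0,1$. If its height is not $L$-adic, then for large $n$ it crosses an entire $n$-cell, so all digits of its height after the $n$th index full rows. Thus $f$ takes finitely many values on the segment, and is constant there.

(2) Choose an $n$-cell containing $z$. Let $Z_n$ be the union of the two maximal horizontal paths of the level $n$ graph which contain its top and bottom. Put $\eta=1$ at the vertices of $Z_n$ and $\eta=0$ at the other vertices. Extend $\eta$ to each $n$-cell as an affine function of $\kappa$. Then $\eta\in\F$, $\Hc(\eta)=0$ and $\eta(z)=1$. As $K$ is closed, every limit of points of $Z_n$ along a subsequence lies in the class of $z$. So the support of $\eta$ is in $U$ for large $n$.

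(3) Let $j$ index a row which is not full, and let $y=0.0jjj\dots$ in base $L$. The point $(1/L,y)$ is in $K$, and by the proof of (1) its class is a single point. Apply (2).
\end{proof}

Put $\E^\infty(f)=\V(f)$ if $f\in\F$ and $\Hc(f)=0$, and $\E^\infty(f)=\infty$ otherwise.

\subsection{Limits of networks}

We use $\Gamma$-convergence on $C(K)$ with the uniform norm. Thus $E^N\to E$ means two things: $E(f)\le\liminf E^N(f^N)$ whenever $f^N\to f$, and each $f$ has a \emph{recovery sequence} $f^N\to f$ with $E^N(f^N)\to E(f)$. Every sequence has a $\Gamma$-convergent subsequence, and it converges if all its subsequential limits agree. Limits of non-negative quadratic forms are lower semicontinuous quadratic forms. See \cite[Chapters 6, 8 and 11]{DM}. It follows that a $\Gamma$-limit of energies is an energy. Below, $N$ may tend to infinity along any sequence of integers.

\begin{lem}\label{lem:gamma}
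Let $(E^N_n)_{n\le N}$ be orbits of length $N$, with $a_0^N\wedge b_0^N$ bounded away from zero.
\begin{enumerate}
\item If $E_0^N\to E$, then $a_0^N\to a(E)$, $b_0^N\to b(E)$, and $\max_{K^N\times K^N}|R_{E_0^N}-R_E|\to0$.
\item If $a_0^N$ and $b_0^N$ are also bounded above, then along a subsequence $E_n^N\to E_n$ for every $n$, where $(E_n)$ is an infinite orbit.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:holder}, functions on $K^N$ with bounded values and bounded energies have uniformly H\"older extensions to $K$. These have uniformly convergent subsequences. Applied to extremal functions, this gives $\liminf a_0^N\ge a(E)$, and $\limsup R_{E_0^N}(z_N,z_N')\le R_E(z,z')$ whenever $z_N\to z$ and $z_N'\to z'$. Recovery sequences give the opposite inequalities, using \eqref{eq:odd} in the case of $a$. The function $R_E$ inherits the H\"older bound and is therefore continuous, so the convergence is uniform. The argument for $b$ is the same.

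(2) By a diagonal argument we may assume that $E_n^N\to E_n$ for all $n$. By (1), $E_0$ is non-degenerate. Restricting recovery sequences to cells gives $E_n\ge\Rep E_{n+1}$. For the converse we must glue recovery sequences on neighbouring cells without adding energy.

For $\epsilon>0$ and $\mathbf z\in\R^I$, let $\Phi_\epsilon(\mathbf z)$ be the minimizer $\zeta$ of
\[ \tfrac12|\zeta-\mathbf z|^2+\epsilon\sum_{\{i,j\}\subset I}|\zeta_i-\zeta_j|. \]
This map is familiar from convex clustering. As the proximal map of a convex function, it is $1$-Lipschitz for the Euclidean norm. The optimality condition reads $z_i-\zeta_i=\epsilon\sum_{k\ne i}s_{ik}$, where $s_{ik}\in[-1,1]$, and $s_{ik}$ is the sign of $\zeta_i-\zeta_k$ when this is non-zero. So $|\zeta_i-z_i|\le\epsilon|I|$. If $\zeta_i>\zeta_j$, then $s_{ij}-s_{ji}=2$ and $s_{ik}\ge s_{jk}$ for $k\ne i,j$, which gives $z_i-z_j>2\epsilon$. Hence
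\begin{equation}\label{eq:fuse}
|z_i-z_j|\le2\epsilon\quad\Longrightarrow\quad\zeta_i=\zeta_j.
\end{equation}

Given $f\in C(K)$, define $F_i\in C(K)$ by $f=F_i\circ T$ on $K_i$. This is a reflected copy of $f_i$. Let $F_i^N$ be a recovery sequence for $F_i$ with respect to $E_{n+1}^N$. Choose positive $\epsilon_N\to0$ with $\epsilon_N\ge\max_i\|F_i^N-F_i\|_\infty$, and put $(G_i^N)_i=\Phi_{\epsilon_N}\circ(F_i^N)_i$.

If $z\in K_i\cap K_j$, then $F_i(Tz)=F_j(Tz)$, and so $G_i^N(Tz)=G_j^N(Tz)$ by \eqref{eq:fuse}. Therefore setting $f^N=G_i^N\circ T$ on $K_i$ defines a continuous function, and $f^N\to f$ uniformly. The Lipschitz property, applied on each edge of the network, gives
\[ E_n^N(f^N)=\sum_iE_{n+1}^N(G_i^N)\le\sum_iE_{n+1}^N(F_i^N)\to\Rep E_{n+1}(f). \]
Thus $E_n\le\Rep E_{n+1}$.
\end{proof}

\begin{prop}\label{prop:limits}
Let $r_N\ge1$ and $c_Kr_N\beta^{-N}\to s\in[0,\infty]$.
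\begin{enumerate}
\item If $0<s<\infty$, then $\rho^ND_N^{r_N}\to\E^s$, and $\E^s$ is the first term of a horizontal orbit.
\item If $s=\infty$, then $\rho^ND_N^{r_N}\to\E^\infty$.
\item If $s=0$, then $D_N^{r_N}/b(D_N^{r_N})\to\B$.
\end{enumerate}
In each case the conductances and the resistances converge as in Lemma~\ref{lem:gamma}(1).
\end{prop}

\begin{proof}
(1) Put $s_N=r_N\beta^{-N}$. The orbit of length $N$ which begins with $\rho^ND_N^{r_N}$ is
\[ E_n^N=s_N\xi^nH_{N-n}+\rho^nV_{N-n}. \]
By Lemma~\ref{lem:test},
\[ s_Nc_{N-n}\le\xi^{-n}a_n^N\le s_N(c_{N-n}+\epsilon)+C_\epsilon\beta^{-n}. \]
We have $b_N^N=\rho^N$, and $r_n^N\ge s_N\beta^n$ by \eqref{eq:crude}. So \eqref{eq:crude} and Lemma~\ref{lem:b} give, once $s_N\beta^n\ge\beta$,
\[ \prod_{k\ge n}\big(1+C_1(s_N\beta^k)^{-\gamma}\big)^{-1}\le\rho^{-n}b_n^N\le1. \]
These bounds and \eqref{eq:crude} show that Lemma~\ref{lem:gamma} applies. Let $N\to\infty$ along a convergent subsequence, then let $n\to\infty$, and then $\epsilon\to0$. The limiting orbit is horizontal, with $A=s$ and $B=1$. By Proposition~\ref{prop:rigid}, $\V$ exists on $\F$ and the limit is $\E^s$, whichever subsequence was chosen.

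(2) For each finite $s'>0$ we eventually have $\rho^ND_N^{r_N}\ge(s'/c_K)H_N+V_N$. By (1), the conductances are bounded away from zero, and every subsequential limit is at least $\sup_{s'}\E^{s'}=\E^\infty$. If $\E^\infty(f)<\infty$, then Lemma~\ref{lem:classes} gives $H_N(f)=0$ and $V_N(f)=Q_N(f)\to\V(f)$. So the constant sequence is a recovery sequence.

(3) Normalize the orbits so that $b_0^N=1$, and fix $n$. By Proposition~\ref{prop:escape}, $r_n^N\ge r_*$ would imply $r_N\ge\beta^{N-n}$, which is false for large $N$. By its transpose, $r_n^N\le r_*^{-1}$ would imply $r_N<1$. Hence Lemma~\ref{lem:gamma} applies, and every limiting orbit is balanced with $b_0=1$. Its first term is $\B$ by Proposition~\ref{prop:bounded}.
\end{proof}

\begin{thm}\label{thm:class}
Let $K$ be a planar generalized Sierpinski carpet. The limit $\V$ exists on $\F$. For each $0<s<\infty$, $(\E^s,\F)$ is a resistance form and a strongly local regular irreducible Dirichlet form on $L^2(K,\mu)$. The homogeneous energies on $K$ are exactly
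\[ c\B,\qquad c\,\E^s,\qquad\text{and the transposes of the }c\,\E^s,\qquad c,s\in(0,\infty), \]
and these are all distinct.
\end{thm}

\begin{proof}
The first two assertions follow from Proposition~\ref{prop:limits}(1) and Corollary~\ref{cor:res}. Every infinite orbit is horizontal, vertical or balanced, so the list is complete by Propositions~\ref{prop:rigid} and~\ref{prop:bounded}. By \eqref{eq:fold}, a homogeneous energy determines its orbit, and hence its type and the constants in \eqref{eq:AB}.
\end{proof}

\section{Convergence of processes}

Let $X^s$ be the diffusion associated with $\E^s$ on $L^2(K,\mu)$, and $X^B$ the Brownian motion associated with $\B$.

The form $\E^\infty$ is the restriction of $\E^1$ to the closed subalgebra of functions which are constant on classes. By Lemma~\ref{lem:classes} these functions separate the classes, so $\E^\infty$ is a resistance form on $K_*$. We give $K_*$ its resistance metric. Since $R_{\E^\infty}\le R_{\E^1}$, the map $\pi$ is continuous and $K_*$ is compact. The form is regular by the Stone--Weierstrass theorem, and it inherits strong locality from $\E^1$. Let $X^\infty$ be the associated diffusion, with reference measure $\mu\circ\pi^{-1}$.

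Put $\tau=|I|\rho$. By \eqref{eq:ss},
\begin{equation}\label{eq:scale}
\E^s(f)=\rho^n\sum_{|w|=n}\E^{\beta^ns}(f_w).
\end{equation}
So the diffusion $X^s$ reflected in an $n$-cell, magnified by $L^n$ and observed at times $\tau^{-n}t$, is $X^{\beta^ns}_t$. The ultraviolet limit is therefore the limit $s\to\infty$, and the large scale limit is $s\to0$.

\subsection{Convergence}

We use the following case of \cite[Theorems 1.2 and 7.1]{Cr}. Let $(F_j,R_j)$ and $(F,R)$ be compact resistance metric spaces, with probability measures $m_j$ and $m_\infty$ of full support and associated processes $Z^j$ and $Z$. Let $\pi_j:F_j\to F$ be continuous, and suppose that
\[ \sup_{z,z'\in F_j}|R_j(z,z')-R(\pi_jz,\pi_jz')|\to0,\qquad m_j\circ\pi_j^{-1}\to m_\infty\text{ weakly},\qquad \pi_j(z_j)\to z. \]
Then $\pi_j(Z^j)$, with $Z^j_0=z_j$, converges weakly in the Skorokhod space $\mathcal D_F[0,\infty)$ to $Z$ started at $z$.

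Define $Y^{N,r}$ on $K^N$ as in the introduction.

\begin{thm}\label{thm:main}
Let $K$ be a planar generalized Sierpinski carpet. The following limits hold weakly in $\mathcal D_K[0,\infty)$ or $\mathcal D_{K_*}[0,\infty)$, whenever the starting points converge.
\begin{enumerate}
\item Let $r_N\ge1$ and $c_Kr_N\beta^{-N}\to s$. Then
\begin{align*}
Y^{N,r_N}\big(2|I|^Nt/b(D_N^{r_N})\big)&\to X^B_t&&\text{if }s=0,\\
Y^{N,r_N}(2\tau^Nt)&\to X_t^s&&\text{if }0<s<\infty,\\
\pi\big(Y^{N,r_N}(2\tau^Nt)\big)&\to X_t^\infty&&\text{if }s=\infty.
\end{align*}
\item $\pi(X^s_t)\to X^\infty_t$ as $s\to\infty$, and $X^s_{t/b(\E^s)}\to X^B_t$ as $s\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\mu_N$ be the measure on $K^N$ obtained by sharing the mass $|I|^{-N}$ of each $N$-cell equally among its corners. Then $\mu_N\to\mu$ weakly. The process associated with $cD_N^r$ on $L^2(K^N,\mu_N)$ is $Y^{N,r}(2c|I|^Nt)$. The result follows from Proposition~\ref{prop:limits} and Croydon's theorem.

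(2) Let $s_j\to\infty$. By Proposition~\ref{prop:limits}(1) we can choose increasing $N_j$, with $r_{N_j}=s_j\beta^{N_j}/c_K\ge1$, such that the resistance metrics of $\rho^{N_j}D_{N_j}^{r_{N_j}}$ and $\E^{s_j}$ differ by at most $1/j$ on $K^{N_j}$. We may also require that $K^{N_j}$ be $1/j$-dense in $K$ for the second metric. Proposition~\ref{prop:limits}(2), applied along $(N_j)$, now shows that $R_{\E^{s_j}}\to R_{\E^\infty}$ uniformly on $K\times K$.

If $s_j\to0$, we argue in the same way after normalizing all forms to have $b=1$, and use Proposition~\ref{prop:limits}(3). This gives $b(\E^{s_j})R_{\E^{s_j}}\to R_\B$ uniformly. In both cases Croydon's theorem applies.
\end{proof}

\subsection{The spectral dimension}

Hambly and Yang \cite{HY} conjectured that a non-fixed-point diffusion has, locally, the spectral dimension of its ultraviolet limit. For carpets we prove the version of this statement for eigenvalue counting functions.

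\begin{thm}\label{thm:spec}
Let $0<s\le\infty$, and let $\mathcal N^s(t)$ be the number of eigenvalues of $\E^s$ not exceeding $t$. There is $C_s<\infty$ such that
\[ C_s^{-1}t^{\log|I|/\log\tau}\le\mathcal N^s(t)\le C_st^{\log|I|/\log\tau},\qquad t\ge1. \]
\end{thm}

\begin{proof}
If $f$ has $\mu$-mean zero on every $n$-cell, then \eqref{eq:osc} and \eqref{eq:crude} give
\[ \|f\|_{L^2(\mu)}^2\le|I|^{-n}\sum_{|w|=n}(\osc f_w)^2\le C_s\tau^{-n}\E^s(f). \]
For $s=\infty$ we use $\E^\infty\ge\E^1$. These functions form a subspace of codimension at most $|I|^n$. By the min-max principle the spectrum is discrete and the upper bound holds.

For the lower bound, place a copy of the function $\eta$ of Lemma~\ref{lem:classes}(3) in each $n$-cell, and extend each copy by zero. These $|I|^n$ functions are constant on classes, and they are orthogonal both in $L^2$ and in energy. By \eqref{eq:scale} each has Rayleigh quotient $\tau^n\V(\eta)/\|\eta\|_{L^2(\mu)}^2$. The min-max principle completes the proof.
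\end{proof}

\subsection{The Sierpinski carpet}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Here $L=3$, $|I|=8$ and $m=2$, so $\xi=3/2$. The shorted network consists of groups of three, two and three parallel unit resistors in series, so $\rho=\frac13+\frac12+\frac13=\frac76$. Hence $\beta=9/7$ and $\tau=28/3$. At heights $1/3$ and $2/3$ the weights are $1,\frac12,1$, so $\omega_1=\omega_2=3/4$ and $c_K=3/2$. Since energies are invariant under the two reflections, transposition has the same effect on them as a quarter turn. The result now follows from Theorems~\ref{thm:class}, \ref{thm:main} and~\ref{thm:spec}.
\end{proof}

\begin{rem}
We end with three comments.
\begin{enumerate}
\item By Proposition~\ref{prop:limits}, for each $t>0$ the ratio $a(D_N^{t\beta^N})/b(D_N^{t\beta^N})$ converges to $a(\E^{c_Kt})/b(\E^{c_Kt})$. This establishes, for the networks used here, the existence of the scaling limit of the resistance ratio predicted in \cite{BHHW95}.
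\item By \eqref{eq:fold}, the forms $\E^s$ have the local symmetry and the reflection symmetry required in \cite{CCQ}. So the heat kernel hypothesis in the uniqueness theorem of that paper cannot be dropped, and neither can the quarter turn in the theorem of \cite{BBKT}.
\item Lemma~\ref{lem:turn} uses planarity, and both reflections are used throughout. We do not know the classification for carpets in higher dimensions, or for forms which are invariant only under translations between cells.
\end{enumerate}
\end{rem}

\end{document}
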